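# Brauer's Realisability Theorem with a Single Element

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible complex representation of a finite group $G$ can be realised over $\mathbb Q(\zeta_n)$, where $n$ is the order of an element of $G$. This replaces the exponent in Brauer's theorem by a single element order. The proof uses semilinear twists to carry Brauer classes through Clifford theory, a rationality theorem for Lusztig induction, and the classification of finite simple groups.

## Introduction

By a theorem of Brauer, every complex representation of a finite group $G$ can be written over $\mathbb Q(\zeta_e)$, where $e$ is the exponent of $G$ [Se, §12.3]. Pasechnik proved the analogue for real representations [Pa], and Rumynin and Taylor proved it for antilinear representations [RT]. Each proof writes a representation as an integer combination of induced ones, and adjoins the roots of unity needed by all of the terms.

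The resulting field is usually enormous. The exponent of the Monster is divisible by fifteen primes, although no element has order above $119$. A monomial representation, on the other hand, needs only the roots of unity belonging to one element.

**Question 1.** *Is one element enough for every irreducible representation?*

There are two things to control. The field must contain the values of the character $\chi$, and it must split the associated Brauer class $[\chi]$, whose order is the Schur index $m(\chi)$.

### Realisability over Cyclotomic Fields

Our main result answers Question 1.

**Theorem A.** *Let $V$ be an irreducible complex representation of a finite group $G$. Then $G$ has an element whose order $n$ is such that $V$ can be realised over $\mathbb Q(\zeta_n)$.*

In particular, $m(\chi)[\mathbb Q(\chi):\mathbb Q]$ divides $\varphi(n)$.

If we forget the Brauer class, we obtain Feit's conjecture [F1], that the conductor of $\chi$ is the order of an element. That statement does not imply Theorem A. It is empty for rational characters, and $Q_8$ shows that $n$ cannot in general be taken to be the conductor.

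### Other Results

Brauer's Induction Theorem supplies a suitable $n$ for one prime at a time. The difficulty is to serve all primes with the same element. The following theorem removes the difficulty at the odd primes.

**Theorem B.** *For every $\chi\in\operatorname{Irr}(G)$ there are $U\le G$ and $\mu\in\operatorname{Irr}(U)$ such that:*

1. *$\mathbb Q(\chi)\subseteq\mathbb Q(\mu)$, and $[\chi]=[\mu]$ in $\operatorname{Br}(\mathbb Q(\mu))$;*
2. *$m(\mu)$ is a power of $2$;*
3. *the largest subfield of $\mathbb Q(\mu)$ of odd degree is a compositum of fields of prime power conductor.*

For groups of Lie type, $U$ is built from a Levi subgroup. We therefore need to know how Lusztig induction affects Brauer classes. The notation below is recalled in Section 3.

**Theorem C.** *Let $t$ be a power of $s$ of odd order, and suppose that $\mathbf L^*=C^\circ_{\mathbf G^*}(t)$ is a Levi subgroup. If $\psi\in\mathcal E(L,s)$ and $\theta=\pm R_L^G\psi$ is irreducible, then $[\theta]=[\psi]$ in $\operatorname{Br}(\mathbb Q(\psi))$.*

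### Earlier Work

Feit's conjecture was proved for solvable groups in [AC] and [FT]. Boltje, Kleshchev, Navarro and Tiep reduced it to a condition on simple groups, which has been checked for several families [BKNT, Tp]. Boltje and Navarro related it to canonical Brauer induction [BN]. These results concern character values, and do not address realisability.

Passing to a proper subgroup with a larger character field is also the strategy of [BKNT]. Our twisted classes are a simple form of the semilinear Schur theory of [Ty], and of Turull's Clifford theory with Schur indices [Tu]. We use Shintani descent in the manner of Asai and Digne–Michel [DM1], $p$-adic cohomology following an idea of Ohmori [Oh], and restriction of scalars as in [Di] and [Ru].

### Loose Ends

Proposition 2.9 extends Theorem A to many antilinear representations. The remaining ones of S-type **A**, in the terminology of [RT], are left open. So is the realisability of real representations over $\mathbb Q(\zeta_n+\zeta_n^{-1})$. We also do not know whether the classification of finite simple groups can be avoided.

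## 1. Semilinear Twists

In this section we set up a relation between characters which preserves Brauer classes and is compatible with Clifford theory.

### 1.1. Notation

Characters take values in $\overline{\mathbb Q}$. We write $\operatorname{Lin}(G)$ for the group of linear characters, $\nu_r$ for the $r$-part of $\nu\in\operatorname{Lin}(G)$, and $Z(\chi)$ for the group of elements which act as scalars.

We identify $\operatorname{Gal}(\mathbb Q^{\mathrm{ab}}/\mathbb Q)$ with $\prod_r\mathbb Z_r^\times$, and write $\sigma_r$ for the components of $\sigma$. Its odd part is $\mathcal O=\prod_r\mathcal O_r$. Each $\mathcal O_r$ is procyclic, and $\mathcal O_2=1$.

We use the following standard facts [Is, Ch. 10], [Ya].

- **(S1)** Suppose that $\chi$ is $K$-valued. Its multiplicity in any virtual representation over $K$ annihilates $[\chi]\in\operatorname{Br}(K)$. If a $K$-valued irreducible character $\psi$ of a subgroup occurs once in $\chi$, then $[\psi]=[\chi]$.
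- **(S2)** The index $m(\chi)$ is the least common multiple of the local indices $m_r(\chi)$. These divide $r-1$ for odd $r$, and divide $2$ for $r=2,\infty$. For a prime $r\nmid|G|$ we have $m_r(\chi)=1$.
- **(S3)** If $\chi$ is real, or $G$ has prime power order, then $m(\chi)\le2$.

### 1.2. Twisted Brauer Classes

Let $K$ be a number field, and put $\mathcal G_K=\operatorname{Gal}(\overline{\mathbb Q}/K)$.

**Definition 1.1.** A *twist* of $G$ over $K$ is a continuous cocycle $\nu\colon\mathcal G_K\to\operatorname{Lin}(G)$. An irreducible character $\psi$ of a subgroup $H$ is *$\nu$-rational* if $\nu_\sigma\cdot\sigma\psi=\psi$ for all $\sigma\in\mathcal G_K$.

Suppose that $\psi$ is $\nu$-rational and is afforded by $\rho$. Then there are $\sigma$-semilinear bijections $A_\sigma$, unique up to scalars, with
$$A_\sigma\rho(h)A_\sigma^{-1}=\nu_\sigma(h)^{-1}\rho(h)\qquad(h\in H).$$
For a continuous choice, the scalars $A_\sigma A_\tau A_{\sigma\tau}^{-1}$ form a $2$-cocycle. We write $[\psi]_\nu\in\operatorname{Br}(K)$ for its class. For $\nu=1$ this is $[\psi]$, which vanishes exactly when $\psi$ can be realised over $K$.

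**Definition 1.2.** Let $\chi\in\operatorname{Irr}(G)$ and $Z(\chi)\le U\le G$. Let $\mu\in\operatorname{Irr}(U)$ lie over the same character of $Z(\chi)$ as $\chi$. We say that $\mu$ *controls* $\chi$ if, whenever $\mu$ is $\nu$-rational for a twist $\nu$ of $G$ over a number field, $\chi$ is $\nu$-rational and $[\chi]_\nu=[\mu]_\nu$.

We call $\chi$ *minimal* if no character of a proper subgroup controls it.

**Lemma 1.3.**

1. *Control is transitive, so every irreducible character is controlled by a minimal one.*
2. *If $\chi=\operatorname{Ind}_U^G\mu$, then $\mu$ controls $\chi$.*
3. *The character $\chi$ is minimal if and only if it is minimal as a character of $G/\ker\chi$.*

*Proof.* For (1), restrict twists to subgroups. For (2), the operators $g\otimes v\mapsto\nu_\sigma(g)^{-1}g\otimes A_\sigma v$ have the same cocycle as the $A_\sigma$. For (3), note that if $\mu$ is $\nu$-rational, then every $\nu_\sigma$ is trivial on $\ker\mu\supseteq\ker\chi$. ∎

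### 1.3. Clifford Theory

Suppose now that $\chi$ is faithful, minimal and non-linear, and is afforded by $W$. By Lemma 1.3 it is primitive. Its restrictions to normal subgroups are therefore homogeneous, and abelian normal subgroups are central.

Let $N$ be minimal among the non-central normal subgroups of $G$. Let $\theta\in\operatorname{Irr}(N)$ lie under $\chi$, and be afforded by $(V,\rho)$. Then $N$ is non-abelian, $\theta$ is faithful, and $N/Z(N)$ is a chief factor of $G$.

By minimality, either $N$ has prime power order, or $N$ is perfect and $N/Z(N)\cong S^k$ for a non-abelian simple group $S$. In both cases $N=[N,G]$, since a central chief factor is cyclic. Hence $\det\rho=1$, and every linear character of $G$ is trivial on $N$.

Write $W=V\otimes V'$, and set
$$\widehat G=\{(T,T')\in \mathrm{SL}(V)\times\mathrm{GL}(V') : T\otimes T'\in G\}.$$
This is a finite central extension of $G$, and it contains $N$ as the normal subgroup $\rho(N)\times1$. On $\widehat G$ we have $\chi=\tilde\theta\beta$. Here $\tilde\theta$ is the character of $V$, and $\beta\in\operatorname{Irr}(\widehat G/N)$ is the character of $V'$, so $\beta(1)<\chi(1)$.

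If $\sigma$ fixes $\theta$, then by Gallagher's theorem $\sigma\tilde\theta=b_\sigma\tilde\theta$ for a unique $b_\sigma\in\operatorname{Lin}(\widehat G/N)$.

**Lemma 1.4.** *Let $\nu$ be a twist of $G$ over $K$, let $N\le\widehat U\le\widehat G$, and let $\beta'\in\operatorname{Irr}(\widehat U/N)$. Then $\tilde\theta\beta'$ is $\nu$-rational if and only if $\theta$ is $K$-valued and $\beta'$ is $b\nu$-rational. In this case*
$$[\tilde\theta\beta']_\nu=[\theta]+[\beta']_{b\nu}.$$
*Furthermore, $\beta$ is minimal.*

*Proof.* The first claim follows by restricting to $N$ and applying Gallagher's theorem. The character $\tilde\theta$ is then $b^{-1}$-rational, and its operators $A_\sigma$ are those of $\theta$. Tensoring them with the operators of $\beta'$ gives the formula.

Suppose that $\beta'$ controls $\beta$. Then $\widehat U$ contains the preimage of $Z(G)$, on which $\tilde\theta\beta'$ and $\chi$ lie over the same character. So $\tilde\theta\beta'$ descends to the image of $\widehat U$ in $G$, and by the formula it controls $\chi$. Hence $\widehat U=\widehat G$. ∎

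## 2. Tame Characters

In this section we isolate the properties of $\theta$ that we need, and deduce Theorems A and B from them.

### 2.1. The Definition

Let $N$ be any finite group, and let $\theta\in\operatorname{Irr}(N)$ be afforded by $\rho$. Let $\sigma\in\mathbb Z_r^\times$ fix $\theta$, and let $y\in\operatorname{Aut}(N)_\theta$. Choose an operator $T$ of finite order which induces $y$ on $\rho(N)$.

Finitely many such operators generate, together with $\rho(N)$, a finite group. By Gallagher's theorem there is therefore a root of unity $c$ with
$$\sigma(\operatorname{tr}\rho(x)T)=c\cdot\operatorname{tr}\rho(x)T\qquad(x\in N).$$
Let $c_\sigma(y)$ be the $r'$-part of $c$. Since $\sigma$ fixes the roots of unity of order prime to $r$, this is independent of $T$. It is multiplicative in both $\sigma$ and $y$, and is trivial on inner automorphisms.

**Definition 2.1.** We call $\theta$ *tame* if the following hold.

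- **(T1)** The index $m(\theta)$ is a power of $2$.
- **(T2)** If $\sigma\in\mathcal O$ fixes $\theta$, then so does every $\sigma_r$.
- **(T3)** For every $r$, and every $\sigma\in\mathcal O_r$ fixing $\theta$, we have $c_\sigma=1$.

Call a pair of primes $(\ell,r)$ *relevant* if $\ell$ is odd and divides $r-1$. This forces $r\ge7$.

By (S2), condition (T1) says that $\ell\nmid m_r(\theta)$ for all relevant pairs. It suffices to check (T2) for pro-$\ell$ elements $\sigma$. It suffices to check (T3) for relevant pairs, with $\sigma$ and $y$ of $\ell$-power order.

### 2.2. Criteria

Throughout this subsection, $(\ell,r)$ is relevant.

**Lemma 2.2.** *Let $\Phi$ be a virtual character of $N$ which vanishes on $r$-singular elements, and suppose that $\ell\nmid\langle\Phi,\theta\rangle$.*

1. *If $\ell\nmid[\mathbb Q(\theta,\Phi):\mathbb Q(\theta)]$, then $\ell\nmid m_r(\theta)$.*
2. *If an $\ell$-element $y$ fixes $\theta$ and $\Phi$, then $c_\sigma(y)=1$ for all $\sigma\in\mathbb Z_r^\times$ fixing $\theta$.*

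*Proof.* Write $\Phi=\sum a_\varphi\Phi_\varphi$ in terms of the projective indecomposable characters for the prime $r$.

The Galois orbit sums of the $\Phi_\varphi$ over an $r$-adic field are realised over that field, because idempotents lift and finite fields have trivial Brauer group. So $\Phi$ is a virtual representation over $\mathbb Q_r(\theta,\Phi)$, and (1) follows from (S1).

For (2), we have $\langle\Phi,\theta\rangle=\sum a_\varphi d_{\theta\varphi}$, and the terms are constant on $y$-orbits. So there is a $y$-invariant $\varphi$ with $\ell\nmid d_{\theta\varphi}$.

Let $\theta'$ extend $\theta$ to $N\rtimes\langle y\rangle$, and write $\sigma\theta'=c\theta'$ with $c\in\operatorname{Lin}\langle y\rangle$. As $\sigma$ fixes the values of $\theta'$ on $r$-regular elements, the reduction of $\theta'$ is invariant under multiplication by $c$. Now $d_{\theta\varphi}$ is the total multiplicity in this reduction of the extensions of $\varphi$, and $\langle c\rangle$ permutes these extensions freely. So the order of $c$ divides $d_{\theta\varphi}$, and $c=1$. ∎

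**Lemma 2.3.** *Suppose that every subgroup $C\rtimes P\le N$, with $C$ a cyclic $\ell'$-group and $P$ an $\ell$-group, lies in a subgroup whose $r$-local indices are all $1$. Then $\ell\nmid m_r(\theta)$.*

*Proof.* By the Witt–Berman theorem [Se, §12.6], an $\ell'$-multiple of $\theta$ is a sum of characters induced from $\mathbb Q_r(\theta)$-valued virtual characters of subgroups $C\rtimes P$. After induction to the larger subgroups, these are virtual representations over $\mathbb Q_r(\theta)$. Now apply (S1). ∎

**Corollary 2.4.** *If $|N|$ is a power of a prime $p$, then $\theta$ is tame.*

*Proof.* Condition (T1) is (S3), and (T2) holds because only $\sigma_p$ acts on $\theta$. For (T3), apply Lemma 2.2. Take $\Phi$ to be the regular character if $\ell\ne p$, and take $\Phi=\theta$ if $\ell=p$. ∎

### 2.3. Proof of Theorem B

The following result is proved in Section 4.

**Theorem 2.5.** *In the situation of Section 1.3, the character $\theta$ is tame.*

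**Proposition 2.6.** *Let $\chi\in\operatorname{Irr}(G)$ be minimal.*

1. *If $\chi$ is $\nu$-rational, then $[\chi]_\nu$ has $2$-power order.*
2. *If $\sigma\in\mathcal O$ and $\nu\in\operatorname{Lin}(G)$ satisfy $\nu\cdot\sigma\chi=\chi$, then $\nu_r\cdot\sigma_r\chi=\chi$ for every $r$.*

*Proof.* We use induction on $\chi(1)$. Both claims are clear for linear characters, and we may assume that $\chi$ is faithful. By Lemma 1.4 the claims hold for $\beta$. Part (1) then follows from the formula of that lemma and (T1).

For (2), restriction to $N$ shows that $\sigma$ fixes $\theta$. By (T2) so does each $\sigma_r$, and by (T3) the character $b_{\sigma_r}$ has $r$-power order. It follows that $b_{\sigma_r}$ is the $r$-part of $b_\sigma$.

Gallagher's theorem gives $b_\sigma\nu\cdot\sigma\beta=\beta$. By induction $b_{\sigma_r}\nu_r\cdot\sigma_r\beta=\beta$. Multiplying by $\tilde\theta$ gives $\nu_r\cdot\sigma_r\chi=\chi$. ∎

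To prove Theorem B, let $\mu$ be a minimal character which controls $\chi$. The three statements are then Definition 1.2 and Proposition 2.6, with $\nu=1$. ∎

### 2.4. Proof of Theorem A

It remains to deal with the prime $2$.

**Lemma 2.7.** *Let $\chi\in\operatorname{Irr}(G)$, and let $\xi$ be a character of odd order of $A=\operatorname{Gal}(\mathbb Q(\chi)/\mathbb Q)$. There is a linear character $\lambda$ of a subgroup $H$ such that $\langle\chi|_H,\lambda\rangle$ is odd, and such that the image $I$ of $\operatorname{Gal}(\mathbb Q^{\mathrm{ab}}/\mathbb Q(\lambda))$ in $A$ has odd order and lies in $\ker\xi$.*

*Proof.* View $\xi$ as taking values in $\overline{\mathbb F}_2$. For a virtual character $\phi$ of $G$, set
$$f(\phi)=\sum_{\tau\in A}\langle\phi,\tau\chi\rangle\,\xi(\tau)\in\overline{\mathbb F}_2.$$
Then $f(\chi)=1$. By Brauer's Induction Theorem, $f(\operatorname{Ind}_H^G\lambda)\ne0$ for some linear character $\lambda$.

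The multiplicities $\langle\operatorname{Ind}_H^G\lambda,\tau\chi\rangle$ are constant on cosets of $I$. Hence $\sum_{\tau\in I}\xi(\tau)\ne0$, which is the required property of $I$. At least one of the multiplicities is odd, and we replace $\lambda$ by the corresponding Galois conjugate. ∎

**Proposition 2.8.** *Suppose that $\mu\in\operatorname{Irr}(U)$ satisfies (T1) and (T2). Then $\mu$ can be realised over $\mathbb Q(\lambda)$, for some linear character $\lambda$ of a subgroup of $U$.*

*Proof.* By (T2), the odd part of $A=\operatorname{Gal}(\mathbb Q(\mu)/\mathbb Q)$ is the direct product of the images $A_r$ of the $\mathcal O_r$. These are cyclic, so we may choose $\xi$ faithful on each of them. Let $\lambda$ be given by Lemma 2.7.

Since $\mathbb Q(\lambda)$ is a full cyclotomic field, $I$ is generated by images of subgroups of the $\mathbb Z_r^\times$. Each such image has odd order, and so lies in $A_r\cap\ker\xi=1$. Thus $\mathbb Q(\mu)\subseteq\mathbb Q(\lambda)$. Over $\mathbb Q(\lambda)$, the class $[\mu]$ has odd order by (S1) and $2$-power order by (T1), so it vanishes. ∎

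To prove Theorem A, apply Proposition 2.8 to the character $\mu$ of Theorem B. Then $\chi$ can be realised over $\mathbb Q(\lambda)=\mathbb Q(\zeta_n)$, where $n$ is the order of $\lambda$. A group with a cyclic quotient of order $n$ has an element of order $n$. ∎

### 2.5. Antilinear Representations

**Proposition 2.9.** *Let $H\le G$ have index two, let $W$ be an irreducible antilinear representation of $G$, and let $\chi$ be an irreducible constituent of $W|_H$. If $W|_H$ is irreducible, assume that $\chi$ satisfies (T1) and (T2), as it does when it is rational or minimal. Then, for some element order $n$ of $H$, the representation $W$ has a model over $E=\mathbb Q(\zeta_n)$. Here we take $E=\mathbb Q(i)$ if $n\le2$.*

*Proof.* If $W|_H$ is reducible, then $W$ is induced from $\chi$, and Theorem A applies.

Otherwise, by [RT, Thm. C], $\chi$ is an integer combination of characters of two kinds. Those of the first kind come from antilinear representations induced from $H$. They contain each $\tau\chi$ with even multiplicity, so $f$ vanishes on them. Those of the second kind are induced from one-dimensional antilinear representations of subgroups not contained in $H$.

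In Proposition 2.8 we may therefore take $\lambda$ of the second kind. Its antilinear extension has a model over $E$, in which one element outside $H$ acts by complex conjugation. So $\chi$ is realised over $E$, and has odd multiplicity in a semilinear representation over $E$. Its semilinear Schur index divides both this multiplicity and $2$ [Ty], and so equals $1$. ∎

## 3. Rationality of Lusztig Induction

In this section we prove Theorem C. General references are [DL] and [DM2].

Let $\mathbf G$ be connected reductive in characteristic $p$, with a Steinberg endomorphism $F$, and put $G=\mathbf G^F$. Let $\mathbf L$ be an $F$-stable Levi complement of a parabolic subgroup with unipotent radical $\mathbf V$, and put $L=\mathbf L^F$. The variety
$$Y=\{x\mathbf V\in\mathbf G/\mathbf V : x^{-1}F(x)\in\mathbf V\cdot F\mathbf V\}$$
is smooth of dimension $d=\dim\mathbf V/(\mathbf V\cap F\mathbf V)$. It carries actions of $G$ on the left and $L$ on the right, and its $\ell$-adic cohomology defines $R_L^G$.

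Let $s$ be a semisimple element of $\mathbf L^{*F}$, and let $\psi$ lie in the Lusztig series $\mathcal E(L,s)$. We use two known results.

- **(L1)** If $C^\circ_{\mathbf G^*}(s)\le\mathbf L^*$, then $H^i_c(Y)\otimes_L\psi=0$ for $i\ne d$, and $R_L^G\psi$ is independent of $\mathbf V$ [BR, §11], [BDR, §§6–7].
- **(L2)** If $C_{\mathbf G^*}(s)\le\mathbf L^*$, then $(-1)^dR_L^G$ is a bijection $\mathcal E(L,s)\to\mathcal E(G,s)$. This is due to Lusztig; see [DM2].

### 3.1. Eigenvalues of Frobenius

Fix a sufficiently divisible $n_0$, so that $F^{n_0}$ is a split Frobenius map over a field $\mathbb F_q$ and stabilises $\mathbf V$.

**Proposition 3.1.** *If $C^\circ_{\mathbf G^*}(s)\le\mathbf L^*$, then $F^{n_0}$ acts on $H^d_c(Y)\otimes_L\psi$ as $q^{d/2}$ times a root of unity.*

*Proof.* Under a regular embedding, the space in question becomes a summand of the corresponding space for the larger group. We may therefore assume that $Z(\mathbf G)$ is connected. Then $\theta=(-1)^dR_L^G\psi$ is irreducible by (L2), so $F^{n_0}$ acts as a scalar.

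Let $n=jn_0$ and $Q=q^j$. We denote $F^n$-fixed points by a subscript $n$. For a class function $f$ on $L$, set
$$(\Omega f)(g)=\frac1{|L|}\sum_{l\in L}\#\{x\in Y: gF^n(x)l^{-1}=x\}\,f(l).$$
By the trace formula, $\Omega\psi=\pm\omega^j\theta$, where $\omega$ is the scalar belonging to $\bar\psi$. As $\bar\psi$ satisfies the same hypothesis as $\psi$, it suffices to prove the claim for $\omega$.

*Step 1: Shintani descent.* For $g'=a^{-1}F(a)\in G_n$, put $g=aF^n(a)^{-1}\in G$. This defines a bijection from the $F$-classes of $G_n$ to the classes of $G$, which preserves averages.

Let $M$ be a $G_n$-module. Call a linear endomorphism $\phi$ of $M$ an *$F$-operator* if $\phi g'=F(g')\phi$ for all $g'\in G_n$. Define $\operatorname{Sh}(M,\phi)(g)=\operatorname{tr}(g'\phi)$.

Let $e_{\mathbf V}$ be the averaging idempotent of $V_n$. Define $\mathcal F(x)=Q^dF(x)e_{\mathbf V}$ on $\overline{\mathbb Q}[G_n]e_{\mathbf V}$. For $l'=b^{-1}F(b)\in L_n$, the trace of $x\mapsto g'\mathcal F(x)l'^{-1}$ is the number of cosets $yV_n$ with
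$$y^{-1}g'F(y)l'^{-1}\in\mathbf V\cdot F\mathbf V.$$
The substitution $x=ayb^{-1}$ identifies these cosets with the points counted in the definition of $\Omega$. Hence, for an $L_n$-module $M$ with an $F$-operator $\phi$,
$$\Omega\operatorname{Sh}(M,\phi)=\operatorname{Sh}\big(\overline{\mathbb Q}[G_n]e_{\mathbf V}\otimes_{L_n}M,\ \mathcal F\otimes\phi\big).\tag{1}$$

*Step 2: the principal series of $L_n$.* Choose $(\mathbf T,\vartheta)$ with $\langle R_T^L\vartheta,\psi\rangle\neq0$, and a Borel subgroup $\mathbf T\mathbf U$ of $\mathbf L$. Let $\vartheta_n$ be the character of $T_n$ which descends to $\vartheta$, and let $I$ be the corresponding principal series module of $L_n$.

For each element $w$ of the Weyl group of $\mathbf L$, choose $h_w\in\mathbf L$ with $h_w^{-1}F(h_w)=\dot w$. We may assume that $h_w\in L_{n_0}$.

By the Bruhat decomposition, the $F$-operators on $I$ are spanned by the maps $x\mapsto F(x)\dot w^{-1}e_{\mathbf U}$, for those $w$ such that ${}^{h_w}\vartheta_n$ is $F$-invariant. Up to a scalar, such a map is the operator $\mathcal F$ for ${}^{h_w}\mathbf T\subset{}^{h_w}(\mathbf T\mathbf U)$. The corresponding pair $({}^{h_w}\mathbf T,\vartheta_w)$ is geometrically conjugate to $(\mathbf T,\vartheta)$.

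Now apply (1) to these tori in $\mathbf L$. By [DL, Thm. 6.2], the function $\operatorname{Sh}(I,\phi)$ lies in the span of $\mathcal E(L,s)$ for every $F$-operator $\phi$. In particular, this holds for $\operatorname{Sh}(\pi,\phi_\pi)$, where $\pi$ is an $F$-invariant irreducible constituent of $I$ and $\phi_\pi$ is an $F$-operator on $\pi$ with $\phi_\pi^n=1$.

For $w=1$, the multiplicity of $\psi$ in (1) has the form $\sum\pm\alpha_i^j$, where the $\alpha_i$ are Frobenius eigenvalues. The signs add up to $\langle R_T^L\vartheta,\psi\rangle\ne0$, so this multiplicity is non-zero for infinitely many $j$. For each such $j$ there is a constituent $\pi$ with
$$c:=\langle\operatorname{Sh}(\pi,\phi_\pi),\psi\rangle\ne0.$$

*Step 3: intertwining operators.* By (L2), the module $\Pi_{\mathbf V}=\overline{\mathbb Q}[G_n]e_{\mathbf V}\otimes_{L_n}\pi$ is irreducible. For two radicals $\mathbf V,\mathbf V'$ of parabolic subgroups with complement $\mathbf L$, put $d(\mathbf V,\mathbf V')=\dim\mathbf V/(\mathbf V\cap\mathbf V')$. Let $J_{\mathbf V'\mathbf V}\colon\Pi_{\mathbf V}\to\Pi_{\mathbf V'}$ be right multiplication by $Q^{d(\mathbf V,\mathbf V')/2}e_{\mathbf V'}$. We claim that
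$$J_{\mathbf V''\mathbf V'}J_{\mathbf V'\mathbf V}=J_{\mathbf V''\mathbf V}.$$

If the distances add, then $\mathbf V'=(\mathbf V'\cap\mathbf V)(\mathbf V'\cap\mathbf V'')$, and the claim follows. If $\mathbf V''=\mathbf V$, then the composite is a scalar. The part of $e_{\mathbf V}e_{\mathbf V'}e_{\mathbf V}$ supported on $L_nV_n$ is $Q^{-d(\mathbf V,\mathbf V')}e_{\mathbf V}$, so this scalar is $1$. These two cases give the claim when $\mathbf V'$ and $\mathbf V''$ are adjacent. The general case follows along a minimal gallery.

The $n$-th power of $\phi_\Pi=Q^{-d/2}\mathcal F\otimes\phi_\pi$ is a closed loop of operators $J$. Hence $\phi_\Pi^n=1$.

*Step 4: heights.* Put $c'=\langle\operatorname{Sh}(\Pi_{\mathbf V},\phi_\Pi),\theta\rangle$. By (1), Step 2 and (L2),
$$(\omega q^{-d/2})^j=\pm c'/c.$$

The values of $\operatorname{Sh}(\pi,\phi_\pi)$ are the values on one coset of a character of a finite group which extends $\pi$. So they are cyclotomic integers of mean square absolute value $1$, and the same holds for their conjugates. Thus $|L|c$ is an algebraic integer, all of whose conjugates have absolute value at most $|L|$. The analogous statement holds for $|G|c'$.

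It follows that infinitely many powers of $\omega q^{-d/2}$ have bounded Weil height. By Kronecker's theorem, it is a root of unity. ∎

### 3.2. Proof of Theorem C

We may assume that $\mathbf L\ne\mathbf G$. Put $K=\mathbb Q(\psi)$ and $\Theta=\theta\boxtimes\bar\psi$. Lusztig induction commutes with Galois conjugation, so $\Theta$ is $K$-valued. We show that $[\Theta]=[\theta]-[\psi]$ vanishes at every place $v$ of $K$.

A Galois automorphism which fixes $\psi$ fixes the $\mathbf L^*$-class of $s$, and hence fixes the central element $t$. So $K$ contains the roots of unity of order $o(t)$. In particular, $K$ has no real places.

Suppose that $v$ lies over a prime $\ell\ne p$. The virtual character of $H^*_c(Y,\mathbb Q_\ell)$ is independent of $\ell$ [DL, Prop. 3.3], and contains $\Theta$ with multiplicity $\pm1$. So (S1) applies.

Suppose that $v\mid p$. The rigid cohomology groups of $Y/\mathbb F_q$ with compact support are finite-dimensional isocrystals, and they satisfy the Lefschetz trace formula [ELS, Ke]. Apply this formula to the twisted forms of $Y$. For $j\ge1$, it shows that $(g,l)F^{jn_0}$ has the same alternating trace on rigid and on $\ell$-adic cohomology.

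By Proposition 3.1, the character $\Theta$ therefore has multiplicity $\pm1$ in the alternating sum of the parts of slope $d/2$. Extend scalars to the Witt vectors of $\overline{\mathbb F}_p$, and let $\phi$ be the crystalline Frobenius. By the Dieudonné–Manin theorem, the equation $\phi^2=p^d$ defines a $(G\times L)$-stable form of each part over the unramified quadratic extension of $\mathbb Q_p$. If $d$ is even, the equation $\phi=p^{d/2}$ defines a form over $\mathbb Q_p$. By (S1), it remains to show that $K_v$ has even residue degree when $d$ is odd.

Fix an $F$-stable maximal torus of $\mathbf L$. Then $d$ counts the roots of $\mathbf V$ which $F$ moves out of $\mathbf V$. A pair of distinct orbits $O,-O$ contributes an even number to this count. So if $d$ is odd, some root $\alpha$ outside $\mathbf L$ lies in the orbit of $-\alpha$.

The dual root takes a value $x\ne1$ at $t$. As $t$ is $F$-fixed, we have $x^{p^a}=x^{-1}$ for some $a$. Since $x$ has odd order, $p$ has even order modulo $o(x)$, and hence modulo $o(t)$. So $K_v$ has even residue degree. ∎

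## 4. Quasisimple Groups

In this section we prove Theorem 2.5. By Corollary 2.4 we may assume that $N$ is perfect, with $N/Z(N)\cong S^k$.

Then $N$ is a quotient of $X^k$, where $X$ is the universal cover of $S$. As $G$ permutes the factors transitively, we may arrange that $\theta=\theta_0^{\boxtimes k}$.

We say that we are in the *generic case* if $\theta_0$ factors through a cover $\mathbf X^F$ of $S$, with $\mathbf X$ simple and simply connected. In that case we take $X=\mathbf X^F$ instead. In all cases, $G$ acts on $X^k$ through $\operatorname{Aut}(X)_{\theta_0}\wr S_k$.

**Lemma 4.1.** *If $\theta_0$ is tame, then so is $\theta$.*

*Proof.* Conditions (T1) and (T2) are immediate. The homomorphism $c_\sigma$ is trivial on the base of the wreath product. It is also trivial on $S_k$, because a permutation of tensor factors has a non-zero rational trace. ∎

### 4.1. The Non-Generic Case

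**Proposition 4.2.** *Outside the generic case, $\theta_0$ is tame.*

*Proof.* By the classification and [GLS, §6.1], either $X=2.A_n$, or $S$ is sporadic, or $S$ is one of
$$A_6,\ A_7,\ {}^2F_4(2)',\ U_4(3),\ Sp_6(2),\ \Omega_7(3),\ G_2(3),\ G_2(4),\ F_4(2),$$
$$L_3(4),\ U_6(2),\ Sz(8),\ \Omega_8^+(2),\ {}^2E_6(2).$$

The group $\operatorname{Out}(S)$ is a $2$-group except in the second row. There $\theta_0$ is non-trivial on $O_2(Z(X))$, on which outer automorphisms of order $3$ act without fixed points [GLS, §6.3]. So $\operatorname{Out}(S)_{\theta_0}$ is always a $2$-group, and (T3) holds.

Let $X=2.A_n$. By the results of Frobenius and Schur, $\mathbb Q(\theta_0)$ is at most quadratic, which gives (T2). Moreover, $\theta_0$ occurs once in an irreducible character of $2.S_n$, and one of these two characters is rational. So (T1) follows from (S1) and (S3).

For the remaining groups we use three facts from the Atlas [At].

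- (a) Element orders in $S$ are at most $119$, and none is $63$, $91$ or $117$.
- (b) The centre $Z(X)$ is a $\{2,3\}$-group. If $3$ divides its order, then the elements of order $3$ in $S$ are real, so no element of order $9$ in $X$ has a central cube.
- (c) If $S$ is not sporadic, its prime divisors are at most $19$. In this case $X$ has no element of order $25$, and no element of order $9$ whose cube commutes with an element of order $7$ or $13$. If moreover $19$ divides $|S|$, then $X$ has no element of order $27$.

For an odd prime $\ell$, facts (a) and (b) give the following.

> $(*)$ There is no element of $X$ of order $aa'$, where $a$ and $a'$ are coprime, and each is either $\ell^2$ or a prime congruent to $1$ modulo $\ell$.

Suppose that (T2) fails for a pro-$\ell$ element $\sigma$. Then some character $\xi$ of $\operatorname{Gal}(\mathbb Q(\theta_0)/\mathbb Q)$, of $\ell$-power order, is non-trivial on a component $\sigma_r$. Since $\xi(\sigma)=1$, it is also non-trivial on a second component. Its conductor is therefore divisible by a number $aa'$ as in $(*)$. By Lemma 2.7 this conductor divides an element order of $X$, which is a contradiction.

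For sporadic $S$, Feit proved that $m(\theta_0)\le2$ [F2]. Otherwise we apply Lemma 2.3 to a subgroup $H=C\rtimes P$, where by (S2) we may assume that $r$ divides $|C|$.

By $(*)$, the group $P$ centralises the $r'$-part of $C$, and so acts on $C$ through a cyclic group. Hence every irreducible character of $H$ is multiplicity free on $P$. By (c), the exponent of $P$ divides $r-1$, so $\mathbb Q_r$ splits $P$. By (S1), all $r$-local indices of $H$ are $1$. This proves (T1). ∎

From now on we are in the generic case, and $p$ is the characteristic of $\mathbf X$.

### 4.2. The Defining Characteristic

Suppose in this subsection that $(\ell,p)$ is relevant. Then $p\ge7$ is good.

We recall the theory of associated cocharacters [Ja, §5], transferred to the group by a Springer isomorphism. A unipotent element $u\ne1$ has an associated cocharacter $\kappa$. This defines a parabolic subgroup $\mathbf P$, and a filtration $\mathbf U_1\supset\mathbf U_2\supset\cdots$ of its unipotent radical, with $u\in\mathbf U_2$. The $\mathbf U_1$-class of $u$ is $u\mathbf U_3$, and $C_{\mathbf U_1}(u)$ is connected. Both $\mathbf P$ and the central cocharacter $\kappa\bmod\mathbf U_1$ of $\mathbf P/\mathbf U_1$ are canonically determined by $u$.

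**Lemma 4.3.** *Let $1\ne u\in X$ be unipotent, and let $B$ be a $p'$-group of automorphisms of $X$ which normalises $\langle u\rangle$. Then $B$ fixes an element $h\in N_X(\langle u\rangle)$ of order $(p-1)_\ell$ which acts faithfully on $\langle u\rangle$.*

*Proof.* The element $\kappa(a)$ acts on $\mathbf U_2/\mathbf U_3$ as multiplication by $a^2$. So if $a^2\equiv i\pmod p$, some element of $\kappa(a)\mathbf U_1$ conjugates $u$ to $u^i$. In particular, all generators of $\langle u\rangle$ are $\mathbf P$-conjugate, and determine the same pair $(\mathbf P,\kappa\bmod\mathbf U_1)$.

Take $a\in\mathbb F_p^\times$ of order $(p-1)_\ell$. The coset $\kappa(a)\mathbf U_1$ is then stable under $F$ and $B$. By Lang's theorem in $C_{\mathbf U_1}(u)$, it contains an element $h_0\in X$ conjugating $u$ to $u^i$.

The intersection of this coset with $N_X(\langle u\rangle)$ is $h_0R$, where $R$ is a $p$-group. By coprime action, $B$ fixes an element of $h_0R$. Let $h$ be the $\ell$-part of this element. It has the same order as $a$, and acts on $\langle u\rangle/\langle u^p\rangle$ as $a^2$. As $\ell$ is odd, the action is faithful. ∎

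**Corollary 4.4.** *Let $\sigma\in\mathbb Z_p^\times$ have $\ell$-power order. Then $\sigma$ fixes every character of $X$, and $c_\sigma=1$. Moreover, $\ell\nmid m_p(\theta_0)$.*

*Proof.* Let $y$ be an automorphism of $\ell$-power order, and let $g\in X\rtimes\langle y\rangle$ have $p$-part $u$. Then $u\in X$. By Lemma 4.3, the element $g=g_{p'}u$ is conjugate to $g_{p'}u^\sigma$. So $\sigma$ fixes every character of $X\rtimes\langle y\rangle$, which proves the first two claims.

For the last claim we use Lemma 2.3. A subgroup $C\rtimes P$ of order divisible by $p$ has the form $\langle u\rangle\rtimes B$, where $B$ is a $p'$-group acting on $\langle u\rangle$ through an $\ell$-group. By Lemma 4.3 it lies in
$$(\langle u\rangle\rtimes\langle h\rangle)\times C_{B\langle h\rangle}(u).$$
The first factor is a Frobenius group with trivial Schur indices, and the second is a $p'$-group. ∎

### 4.3. A Dichotomy

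In type A we have $X=\mathrm{SL}_n^\epsilon(q)$, and we put $\widetilde X=\mathrm{GL}_n^\epsilon(q)$. In all other types, put $\widetilde X=X$. Choose $\tilde\theta_0\in\mathcal E(\widetilde X,\tilde s)$ lying over $\theta_0\in\mathcal E(X,s)$.

Let $\mathcal Z$ be the stabiliser of $\tilde\theta_0$ in the cyclic group $\operatorname{Lin}(\widetilde X/X)$, and put $e=|\mathcal Z|$. Then $\tilde\theta_0|_X$ is a sum of $e$ distinct irreducible characters.

Choose an integer $m$ such that, for every element $x$ of the finite dual group, $x^m$ is

- the odd part of $x^e$, in type A;
- the part of $x$ of order prime to $30$, in the other types.

Put $t=s^m$. The centraliser of $\tilde s^m$ is a Levi subgroup, and in particular is connected. This is clear in type A. In the other types it holds because the primes above $5$ are good and do not divide $|Z(\mathbf X)|$.

**Proposition 4.5.** *If $t=1$, then $\theta_0$ is tame.*

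*Proof.* Corollary 4.4 deals with (T1) and (T3) for the relevant pairs $(\ell,p)$. Let $(\ell,r)$ be a relevant pair with $r\ne p$.

*Outside type A.* Let $\mathcal E$ be the union of the Lusztig series of $r'$-elements. It contains $\theta_0$, and is stable under automorphisms and Galois conjugation.

As $r$ is good and prime to $|Z(\mathbf X)|$, the reductions of the characters in $\mathcal E$ form a $\mathbb Z$-basis of the virtual Brauer characters [GH, Ge]. For ${}^2F_4$, see also [Hi]. In types ${}^2B_2$ and ${}^2G_2$ the Sylow $r$-subgroups are cyclic, and $\mathcal E$ is the set of non-exceptional characters.

It follows that $\mathbb Z_r^\times$ fixes $\theta_0$. Together with Corollary 4.4, this shows that if $\sigma$ is pro-$\ell$, then all of its components other than $\sigma_\ell$ fix $\theta_0$. This gives (T2).

Now let $\Phi$ be the member of the dual basis of virtual projective characters which corresponds to $\theta_0$. It is fixed by every automorphism and every Galois automorphism fixing $\theta_0$. Lemma 2.2 gives (T1) and (T3).

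*Type A.* Let $E$ be the group of field and graph automorphisms. By [CS, §4], which rests on work of Kawanaka, there is an $E$-invariant generalised Gelfand–Graev character $\Gamma$ of $X$ with $\langle\Gamma,\tilde\theta_0|_X\rangle=1$. It is induced from a $p$-subgroup, and takes values in $\mathbb Q(\zeta_p)$. By Corollary 4.4 it is fixed by $\mathcal O$.

After conjugating by $\widetilde X$, we may assume that $\langle\Gamma,\theta_0\rangle=1$. Then (T1) follows from Lemma 2.2. Moreover, $\operatorname{Aut}(X)_{\theta_0}$ is generated by $\widetilde X_{\theta_0}$ and $E_{\theta_0}$ [CS, §4].

The character $\tilde\theta_0$ is labelled by a partition-valued function $\Lambda$ on the roots of unity of order prime to $p$. Its support is the set of eigenvalues of $\tilde s$. The Galois group acts on labels through its action on roots of unity. The group $\operatorname{Lin}(\widetilde X/X)$ acts by translations by roots of unity $z$ with $z^{q-\epsilon}=1$.

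Since $t=1$, the odd parts of the eigenvalues lie in a single coset $\prod_{r\ne2}\alpha_r\mathcal Z_r$, where $\mathcal Z_r$ is the $r$-part of $\mathcal Z$. Since $\Lambda$ is $\mathcal Z$-invariant, its values over this coset depend only on the $2$-part of the argument.

Let $\sigma\in\mathcal O$ fix $\theta_0$, so that $\sigma\tilde\theta_0=z\tilde\theta_0$ for some $z$. Then $\sigma_r(\alpha_r)\in z_r\alpha_r\mathcal Z_r$ for every odd $r$, and hence
$$\sigma_r\tilde\theta_0=z_r\tilde\theta_0.\tag{2}$$
Thus $\sigma_r\theta_0$ is a constituent of both $\tilde\theta_0|_X$ and $\Gamma$, and so equals $\theta_0$. This proves (T2).

Finally, let $\sigma\in\mathcal O_r$ have $\ell$-power order and fix $\theta_0$. By Lemma 2.2, the homomorphism $c_\sigma$ is trivial on $E_{\theta_0}$. The Clifford correspondent $\theta'$ of $\tilde\theta_0$ extends $\theta_0$ to $\widetilde X_{\theta_0}$, and (2) gives $\sigma\theta'=z_r\theta'$. As $z_r$ has $r$-power order, $c_\sigma$ is also trivial on $\widetilde X_{\theta_0}$. This proves (T3). ∎

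It remains to show that $t\ne1$ contradicts the minimality of $\chi$.

### 4.4. A Canonical Levi Subgroup

Let $\mathbf L$ be an $F$-stable Levi subgroup of $\mathbf X$, and let $\psi\in\operatorname{Irr}(L)$ occur in $R_T^L\vartheta$. We view $\vartheta$ as a character of the cocharacter lattice $X_*(\mathbf T)$, by means of the isomorphism $X_*(\mathbf T)/(F-1)X_*(\mathbf T)\cong\mathbf T^F$.

Call $(\mathbf L,\psi)$ *admissible* if $R_L^X\psi=\pm\theta_0$, and the roots of $\mathbf L$ are exactly those $\alpha$ with $\vartheta^m(\alpha^\vee)=1$. In dual terms, the second condition says that $\mathbf L^*=C^\circ(t)$.

For an admissible pair, $\vartheta^m$ descends to a character $\eta$ of the lattice $D=X_*(\mathbf L/[\mathbf L,\mathbf L])$. This character depends only on $\psi$, and has order $o(t)$. The set of admissible pairs is stable under $\operatorname{Aut}(X)_{\theta_0}$.

**Lemma 4.6.** *The admissible pairs form a single $X$-conjugacy class. An element of $\mathbf X_{\mathrm{ad}}^F$ which stabilises an admissible pair $(\mathbf L,\psi)$ lies in the image of $\mathbf L$.*

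*Proof.* Define admissible pairs for $\tilde\theta_0$ in the same way. By duality and (L2), there is exactly one such pair $(\widetilde{\mathbf L},\tilde\psi)$ up to conjugacy. Since $C(\tilde s^m)$ is connected, an element which normalises $\widetilde{\mathbf L}$ and fixes $\tilde\eta$ lies in $\widetilde{\mathbf L}$. Outside type A, this proves the lemma.

In type A, let $z\in\mathcal Z$. The pair $(\widetilde{\mathbf L},z\tilde\psi)$ is admissible, and it has the same $\tilde\eta$ because $z^m=1$. Hence $z\tilde\psi=\tilde\psi$. Conversely, any $z$ which fixes $\tilde\psi$ fixes $\tilde\theta_0$. So $\tilde\psi|_L$ has exactly $e$ constituents.

By (L1), the map $(-1)^dR_L^X$ sends each constituent to a non-zero character. These characters add up to $\tilde\theta_0|_X$, so they are its $e$ irreducible constituents. Exactly one constituent $\psi$ is therefore sent to $\theta_0$.

Any admissible pair for $\theta_0$ lies under an admissible pair for $\tilde\theta_0$, as one sees by choosing a character above it and multiplying by a suitable $z$. Uniqueness follows, since $\widetilde X=X\widetilde L$.

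Finally, if $g\in\widetilde X$ stabilises $(\mathbf L,\psi)$, then ${}^g\tilde\psi=z\tilde\psi$ for some $z$. Applying Lusztig induction gives $z\in\mathcal Z$. So $g$ fixes $\tilde\psi$, and lies in $\widetilde L$. ∎

Fix an admissible pair $(\mathbf L,\psi)$, and let $U_0$ be its stabiliser in $\operatorname{Aut}(X)$. By Lemma 4.6 we have $U_0\operatorname{Inn}(X)=\operatorname{Aut}(X)_{\theta_0}$, and $U_0\cap\operatorname{Inn}(X)$ is the image of $L$.

We want $U_0$ to act on a Deligne–Lusztig variety, and for this we use restriction of scalars.

Write $F=\gamma F_0^f$. Here $F_0$ is the $p$-Frobenius, or the exceptional endomorphism when there is one, and $\gamma$ lies in the group $\Gamma_0$ of algebraic graph automorphisms. By [GLS, §2.5],
$$\operatorname{Aut}(X)=\mathbf X_{\mathrm{ad}}^F\rtimes\big((C_{\Gamma_0}(\gamma)\times\langle F_0\rangle)/\langle F\rangle\big).$$

Put
$$\underline{\mathbf X}=\{(x_i)_{i\in\mathbb Z}:x_{i+f}=\gamma^{-1}x_i\}\cong\mathbf X^f,\qquad \underline F(x)_i=F_0(x_{i-1}).$$
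Then $\underline{\mathbf X}^{\underline F}\cong X$. The group $\operatorname{Aut}(X)$ acts on $\underline{\mathbf X}$ by algebraic automorphisms commuting with $\underline F$, where $F_0$ acts as the shift.

The Levi subgroup $\underline{\mathbf L}=\prod_{0\le i<f}F_0^i\mathbf L$ has fixed points $L$, and the radical $\prod F_0^i\mathbf V$ gives back the variety $Y$. By (L1), any parabolic subgroup with complement $\underline{\mathbf L}$ induces $\psi$ to $\pm\theta_0$, with cohomology in a single degree.

**Lemma 4.7.** *Some parabolic subgroup of $\underline{\mathbf X}$ with complement $\underline{\mathbf L}$ is stable under $U_0$.*

*Proof.* The group $U_0$ acts on $\underline D=X_*(\underline{\mathbf L}/[\underline{\mathbf L},\underline{\mathbf L}])$, and permutes its $f$ summands by rotations. Let $U_1$ be the kernel of this permutation action. By Lemma 4.6, the group $U_1$ acts on the summand $D$ through a group $\overline U_1$ whose order divides $|\Gamma_0|$. This order is prime to $o(t)$.

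Let $\alpha$ be a root outside $\mathbf L$. As $\overline U_1$ fixes $\eta$,
$$\eta\Big(\sum_{u\in\overline U_1}u\alpha^\vee\Big)=\eta(\alpha^\vee)^{|\overline U_1|}\ne1.$$
So the sum is non-zero in $D$, and the $U_0$-orbit sum of $\alpha^\vee$ is non-zero in $\underline D$. Applying $F_0$ gives the same conclusion in the other factors.

There is therefore a $U_0$-invariant linear form on $\underline D$ which is non-zero on every coroot outside $\underline{\mathbf L}$. The roots on whose coroots it is positive define the required parabolic subgroup. ∎

### 4.5. Proof of Theorem 2.5

By Lemma 4.1 and Propositions 4.2 and 4.5, it suffices to exclude the case $t\ne1$. Suppose that $t\neq1$, so that $L\ne X$.

Let $U\le G$ be the preimage of $U_0\wr S_k$. Then $UN=G$, and $L_N=U\cap N$ is the image of $L^k$. Hence $U$ is a proper subgroup containing $Z(G)$. We construct a character of $U$ which controls $\chi$.

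Let $\underline Y$ be the variety of the parabolic subgroup of Lemma 4.7. The group $X^k\rtimes U$ acts on $\underline Y^k$, with $X^k$ acting by left translation and $U$ by automorphisms. For $l\in L^k$ with image $\bar l\in U$, the element $(l^{-1},\bar l)$ acts as right translation by $l^{-1}$.

Let $M$ be the part of the cohomology belonging to $\Psi=\psi^{\boxtimes k}$. It lies in a single degree, and the kernel of $X^k\to N$ acts trivially on it. So $M$ is a module for
$$\Delta=N\rtimes U\cong\{(g,u)\in G\times U: gu^{-1}\in N\}.$$
Its character $\Theta$ extends the irreducible character $\theta\boxtimes\bar\Psi$ of $N\times L_N$.

The idempotent which cuts out $M$ has coefficients in $\mathbb Q(\psi)$. Lefschetz numbers of automorphisms of finite order are integers [DL, Prop. 3.3]. Hence $\Theta$ is $\mathbb Q(\psi)$-valued. By (S1) and Theorem C,
$$[\Theta]=k([\theta_0]-[\psi])=0.$$
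Thus $M$ can be realised over $\mathbb Q(\psi)$.

Now consider the functors
$$W_1\mapsto\operatorname{Hom}_{N\times1}(M,W_1),\qquad W_2\mapsto(M\otimes W_2)^{1\times L_N}.$$
They are mutually inverse equivalences between $G$-modules lying over $\theta$ and $U$-modules lying over $\Psi$. Indeed, this can be checked on $N\times L_N$. Let $W'$ be the irreducible $U$-module corresponding to $W$, and let $\mu$ be its character. For $z\in Z(G)$ the element $(z,z)$ acts trivially on $M$, so $\mu$ and $\chi$ lie over the same character of $Z(G)$.

Suppose that $\mu$ is $\nu$-rational over $K$, with operators $A_\sigma$. Each $\nu_\sigma$ is trivial on $N$, so $\psi$ is $K$-valued. We may therefore choose a $K$-form of $M$.

The operators $\sigma\otimes A_\sigma$ preserve $(M\otimes W')^{1\times L_N}\cong W$. Since $\nu_\sigma(u)=\nu_\sigma(g)$ for $(g,u)\in\Delta$, they show that $\chi$ is $\nu$-rational. They have the same cocycle as the $A_\sigma$, so $[\chi]_\nu=[\mu]_\nu$.

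Thus $\mu$ controls $\chi$, which contradicts minimality. This proves Theorem 2.5, and completes the proofs of Theorems A and B. ∎
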